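# Non-equivariant bubbles and the failure of soliton resolution for wave maps into the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-time singularities of wave maps from $\mathbb R^{1+2}$ to the round sphere $\mathbb S^d$, $d\ge3$. Along a sequence of times, such a singularity is described by concentrating harmonic maps, called bubbles. The soliton resolution conjecture predicts that one list of bubbles describes it at all times.

We construct $C^\infty$ solutions which blow up with a bubble that has no continuous symmetry. The shape of the bubble can be made to sweep out a continuum of mutually inequivalent harmonic maps. In one example, the singularity consists of one bubble along one sequence of times and of two bubbles along another. Thus soliton resolution with fixed profiles is false for these targets, even modulo all symmetries.

The proof makes a degree-two harmonic map move slowly in its moduli space. We build an approximate solution to all orders and correct it by an energy estimate adapted to the moving zero modes.

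# 1. Wave maps into spheres

## 1.1 Introduction

A wave map $u:(t,x)\mapsto u(t,x)\in\mathbb S^d\subset\mathbb R^{d+1}$, $x\in\mathbb R^2$, is a solution of

$$\Box u+(\partial^\alpha u\cdot\partial_\alpha u)\,u=0,\qquad \Box=\partial_t^2-\Delta,\quad \partial^\alpha f\,\partial_\alpha g=f_tg_t-\nabla f\cdot\nabla g. \tag{1.1}$$

The energy $\frac12\int|u_t|^2+|\nabla u|^2$ is conserved and scale invariant. The static solutions of finite energy are the harmonic maps of $\widehat{\mathbb C}=\mathbb R^2\cup\{\infty\}$. They include all rational maps onto an equatorial two-sphere.

If a solution blows up, then suitable rescalings converge, along a sequence of times, to a Lorentz transform of a nonconstant harmonic map [St, ST]. Such a limit is called a bubble. For round spheres, finitely many bubbles account for the energy concentrating inside the light cone along a sequence of times [Gr]. Two questions remain.

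1. Can a bubble be non-equivariant, that is, without rotational symmetry?
2. Is the decomposition into bubbles independent of the sequence of times, as the soliton resolution conjecture predicts?

We show that for $d\ge3$ the answers are yes and no, already for smooth data. It is enough to treat $d=3$, since $\mathbb S^3$ is totally geodesic in $\mathbb S^d$. The target $\mathbb S^2$ is not covered.

### 1.1.1 Organization of the paper

Section 1.2 describes the harmonic maps that we use. Section 1.3 reviews earlier work, and Section 1.4 draws the consequences of the main theorem. That theorem is stated and proved in Section 2. The appendix contains two linear lemmas.

## 1.2 Static solutions

### 1.2.1 A family of harmonic maps

Identify $\mathbb R^2$ with $\mathbb C$ and set

$$\Sigma(V)=\frac{(2\operatorname{Re}V,\ 2\operatorname{Im}V,\ |V|^2-1,\ 0)}{1+|V|^2},\qquad Q_s(y)=\Sigma\Big(y-\frac sy\Big),\qquad s>0 .$$

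Each $Q_s$ is harmonic, has energy $8\pi$, and satisfies $Q_s(\infty)=e_3$. Its critical points are exactly $y=\pm i\sqrt s$, so it is not equivariant about any centre.

The critical values lie at distance $\pi-2\arctan(2\sqrt s)$ from $Q_s(\infty)$. This distance is unchanged by affine maps of the plane and isometries of the target. Hence the maps $Q_s$ are pairwise inequivalent under the symmetries of (1.1).

As $s\to0$, we have $Q_s(y)\to\Sigma(y)$ and $Q_s(sy)\to\Sigma(-1/y)$ locally smoothly in $\mathbb C\setminus\{0\}$. Each limit has energy $4\pi$, so no energy is left elsewhere:

$$\big\|\nabla\big(Q_s(y)-\Sigma(y)-\Sigma(-s/y)\big)\big\|_{L^2}\to0 . \tag{1.2}$$

Call an $\mathbb R^4$-valued function *symmetric* if

$$f(-y)=\operatorname{diag}(-1,-1,1,-1)f(y),\qquad f(\bar y)=\operatorname{diag}(1,-1,1,-1)f(y).$$

The maps $Q_s$ are symmetric. Define $J$ by $Je_2=e_4$, $Je_4=-e_2$, $Je_1=Je_3=0$. The rotations $R_\theta=e^{\theta J}$ preserve symmetry.

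### 1.2.2 The zero modes

On tangent fields, meaning $\eta\cdot Q_s=0$, the Jacobi operator and its quadratic form are

$$L\eta=-\Delta\eta-|\nabla Q_s|^2\eta-2(\nabla Q_s\cdot\nabla\eta)Q_s,\qquad q(\eta)=\int|\nabla\eta|^2-|\nabla Q_s|^2|\eta|^2 .$$

Put $\Lambda=-y\cdot\nabla$ and $h=Q_s\cdot e_2$. The fields

$$Z_1=\Lambda Q_s,\qquad Z_2=JQ_s=h\,e_4,\qquad Z_3=\partial_sQ_s$$

are symmetric, smooth on $\widehat{\mathbb C}$, and annihilated by $L$. At infinity, $Z_i=T_i+O(|y|^{-d_i-1})$, where $(d_1,d_2,d_3)=(1,1,3)$ and

$$T_1=\frac{2(y_1e_1+y_2e_2)}{|y|^2},\qquad T_2=\frac{2y_2e_4}{|y|^2},\qquad T_3=2\operatorname{Re}(\bar y^{-3})\,e_1+2\operatorname{Im}(\bar y^{-3})\,e_2 . \tag{1.3}$$

These leading terms are harmonic and independent of $s$. Only $Z_3$ belongs to $L^2$.

Write $\langle\cdot,\cdot\rangle$ for the pairing of $L^2(\mathbb R^2)$. Fix symmetric tangent fields $\Xi_j$, compactly supported and smooth in $(s,y)$, with $\langle Z_i,\Xi_j\rangle=\delta_{ij}$. Combinations of the $Z_i$ multiplied by a radial cut-off will do.

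**Lemma 1.** *On symmetric tangent fields in $H^1(\widehat{\mathbb C})$, the form $q$ is nonnegative, and its null space is spanned by $Z_1,Z_2,Z_3$. If $\langle\zeta,\Xi_i\rangle=0$ for all $i$, then*

$$\int|\nabla\zeta|^2+(1+|y|^2)^{-2}|\zeta|^2\le K(s)\,q(\zeta), \tag{1.4}$$

*with $K$ locally bounded on $(0,\infty)$.*

*Proof.* The form is conformally invariant. It splits into a part tangent to the equatorial $\mathbb S^2$ and a part along $e_4$.

On the first part, $q$ is the squared $L^2$ norm of the Cauchy–Riemann operator, by the Bogomolny identity. Its null space consists of the holomorphic variations $\delta V=P(y)/y^2$ of $V=y-s/y$, with $\deg P\le4$. The symmetric ones are the real combinations of $y$ and $1/y$. These give $Z_1$ and $Z_3$.

A symmetric $e_4$-component is odd under $y\mapsto\bar y$. We may therefore use the Dirichlet problem on the upper half of $\widehat{\mathbb C}$. Since $\operatorname{Im}V=(1+s|y|^{-2})\operatorname{Im}y$, the solution $h$ of $\Delta h+|\nabla Q_s|^2h=0$ is positive there and vanishes on the boundary. Thus $0$ is the lowest Dirichlet eigenvalue, and it is simple.

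Inequality (1.4) follows by Rellich compactness. ∎

### 1.2.3 Two integrals

The motion of $s$ is governed by

$$\alpha(s)=\langle\Lambda^2Q_s,Z_3\rangle,\qquad \kappa(s)=-\langle J^2Q_s,Z_3\rangle=\int h\,\partial_sh .$$

**Lemma 2.** *As $s\to0$, we have $\alpha(s)=8\pi s\log(1/s)+O(s)$ and $\kappa(s)\to\pi$.*

*Proof.* A value $V$ has two preimages $y_\pm$. They satisfy $y_++y_-=V$ and $|dy_\pm/dV|^2=|y_\pm|^2/|V^2+4s|$. The metric of $\mathbb S^2$ is $4|dV|^2/(1+|V|^2)^2$, and $Z_3$ corresponds to $\delta V=-1/y$. So for a vector field $Y(V)$ on $\mathbb S^2$,

$$\langle Y,Z_3\rangle=-4\int_{\mathbb C}\frac{\operatorname{Re}(YV)}{(1+|V|^2)^2\,|V^2+4s|}\,d^2V .$$

We have $\Lambda^2V=V$ and $(\Lambda V)^2=V^2+4s$. Hence the tangential part of $\Lambda^2Q_s$ is

$$Y=V-\frac{2\bar V(V^2+4s)}{1+|V|^2}.$$

For $\kappa$ we take $Y=h\operatorname{grad}h=\frac i2h\,(1+V^2)$. Writing $V^2=\varrho e^{i\varphi}$ gives

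$$\alpha=2\iint\frac{(\varrho-1)\cos\varphi+8s}{(1+\varrho)^3\,|\varrho e^{i\varphi}+4s|}\,\varrho\,d\varrho\,d\varphi,\qquad
\kappa=\iint\frac{1-\cos\varphi+\varrho(\cos\varphi-\cos2\varphi)}{(1+\varrho)^3\,|\varrho e^{i\varphi}+4s|}\,\varrho\,d\varrho\,d\varphi .$$

The second integral is continuous at $s=0$, where it equals $2\pi\int_0^\infty(1+\varrho)^{-3}d\varrho=\pi$.

In the first integral, the term $8s$ and the disc $\varrho\le8s$ contribute $O(s)$. Outside this disc,

$$|\varrho e^{i\varphi}+4s|^{-1}=\varrho^{-1}-4s\varrho^{-2}\cos\varphi+O(s^2\varrho^{-3}).$$

Therefore $\alpha=8\pi s\int_{8s}^\infty\frac{1-\varrho}{\varrho(1+\varrho)^3}\,d\varrho+O(s)$. ∎

We fix $s_0\in(0,1]$ such that $\alpha>0$ and $\kappa>0$ on $(0,s_0]$.

## 1.3 The dynamic problem

The earlier results closest to ours are the following. None is used in the proof.

- **Construction of singularities.** Blow-up into $\mathbb S^2$ was constructed in [KST, RS, RR], and towers of concentric bubbles in [JK, KP]. Krieger, Miao and Schlag [KMS] treated non-equivariant perturbations of the solutions of [KST]. In all these works the bubbles themselves are equivariant.
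- **Soliton resolution.** Duyckaerts, Jia, Kenig and Merle [DJKM] proved a continuous-time description of blow-up into $\mathbb S^2$ for energies slightly above that of one degree-one bubble. Jendrej and Lawrie [JL] proved the conjecture for equivariant maps. For equivariance degree at least two, the radiation left by a blow-up cannot be smooth [JYZ].
- **Non-uniqueness.** Engelstein and Mendelson [EM] obtained different bubbles along different sequences of times, for a specially constructed smooth target.

Several ideas in our proof have precedents. Slow motion in a moduli space goes back to Manton [Ma] and, for this equation, to Ward [Wa]; see [Sp] for a proof on the torus. That radiation can dictate the scale of a bubble appears in [KST, JLR, Pi]. Internal rotation as a support against collapse is familiar from Q-lumps [Le]. Iterated inner and outer corrections are used in [KST], and solving away from the singular time by compactness goes back to [Me].

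## 1.4 Application to soliton resolution

Put the singular time at $t=0$, approached from $t>0$. Say that $u$ has a *resolution into $N$ solitons* if, as $t\to0$,

$$\nabla u(t)=G_0(t)+\sum_{j=1}^N\frac1{\lambda_j(t)}\,G_j(t)\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)+o_{L^2}(1). \tag{1.5}$$

Here $G_0(t)$ stays in a compact subset of $L^2$, and the other $G_j(t)$ stay in a compact subset of $L^2\setminus\{0\}$. The parameters satisfy $\lambda_j\to0$ and

$$\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\frac{|x_i-x_j|}{\lambda_i}\to\infty\qquad(i\ne j).$$

The conjecture predicts (1.5) with each $G_j$, $j\ge1$, the gradient of a fixed boosted harmonic map. Our definition is weaker. It allows time-dependent rotations, and even profiles that move in a compact family.

**Corollary 3.** *There are wave maps into $\mathbb S^3$, with $C^\infty$ data that are constant outside a compact set, which blow up in finite time in each of the following ways.*

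1. *Up to a time-dependent rotation, the solution concentrates the single non-equivariant bubble $Q_s$, for any given $s\in(0,s_0]$.*
2. *Up to rotation, every $Q_s$ with $0<s\le s_0$ is a bubble of the same solution. This solution has no resolution into $N$ solitons, for any $N$.*

*Proof.* Apply Theorem 4 below with $I=\{s\}$ for the first claim and $I=[0,s_0]$ for the second.

If (1.5) holds, every sequence of times has a subsequence along which the $G_j$ converge. Along it, $N$ is the maximal number of pairwise orthogonal concentrating scales and centres at which $\nabla u$ has a nonzero weak limit. By Theorem 4, this number is $1$ when $s(t_n)\to s_0$. By (1.2), it is $2$ when $s(t_n)\to0$. ∎

The corollary does not contradict the weaker assertion that $u(t)$ approaches the set of all multi-bubble configurations, with no compactness for the profiles. For the harmonic map heat flow, that assertion is proved in [JLS].

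# 2. Collapse of a rotating harmonic map

## 2.1 Notation

1. We set $\varepsilon=\varepsilon(t)=e^{-1/t}$ for $t>0$, and $\varepsilon(t)=0$ for $t\le0$. We write $\omega=\dot\varepsilon/\varepsilon=t^{-2}$, $r=|x|$, $y=x/\varepsilon$ and $\vartheta=\arg x$. Also $\langle y\rangle=(1+|y|^2)^{1/2}$.
2. The norm $\|\cdot\|$ is that of $L^2(\mathbb R^2)$, and $\partial=(\partial_t,\nabla)$. The notation $O(\varepsilon^\infty)$ means $O(\varepsilon^m)$ for every $m$.
3. Given functions $s(t)$ and $\theta(t)$, we put
$$U(t,x)=R_{\theta(t)}Q_{s(t)}(x/\varepsilon(t)),\qquad \Omega=\dot\theta .$$
4. The letter $K$ denotes a locally bounded function on $(0,s_0]$, evaluated at $s(t)$. The letter $C$ denotes a constant. Both may change from line to line. Neither depends on the admissible path $s(\cdot)$, a notion defined in Section 2.4.
5. The *weight* of a monomial $|y|^n(\log|y|)^le^{im\vartheta}$, with $n,m\in\mathbb Z$ and $l\ge0$ an integer, is $n+|m|/3$. The class $\mathcal A_k$ consists of the smooth functions $\Phi(s,y)$ with an asymptotic expansion at $y=\infty$ in monomials of weight at most $k$, finitely many for each $n$. The expansion is required to hold with all derivatives in $(s,y)$, locally uniformly in $s$.
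6. For $f\in\mathbb R^4$ we write $f'=(f^1,f^2,f^4)$.
7. *Asymptotic summation* means Borel's procedure of adding the terms of a series with successively smaller cut-offs. The cut-offs depend only on bounds for the terms. So the procedure is uniform over any family for which those bounds are uniform.

Functions smooth on $\widehat{\mathbb C}$ belong to $\mathcal A_0$. The operators $\Lambda$ and $\partial_s$ preserve $\mathcal A_k$. For $\Phi\in\mathcal A_k$ and $\Psi\in\mathcal A_l$, polar coordinates show that

$$\Phi\Psi\in\mathcal A_{k+l},\qquad \Delta\Phi\in\mathcal A_{k-2},\qquad \nabla\Phi\cdot\nabla\Psi\in\mathcal A_{k+l-2}. \tag{2.1}$$

If $\Phi\in\mathcal A_{2j}$ is symmetric, then $\Phi'$ is odd. Its expansion then contains only odd $m$, and hence only $n\le2j-1$.

## 2.2 Main result

**Theorem 4.** *Let $I\subset[0,s_0]$ be a closed interval, possibly a point. There exist $t_0>0$, smooth functions $s:(0,t_0]\to(0,s_0]$ and $\theta:(0,t_0]\to\mathbb R$, and wave maps*

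$$u\in C^\infty\big((0,t_0]\times\mathbb R^2;\mathbb S^3\big),\qquad u^*\in C^\infty\big([0,t_0]\times\mathbb R^2;\mathbb S^3\big),$$

*with the following properties.*

1. *The set of limit points of $s(t)$ as $t\to0$ is $I$.*
2. *We have $u=u^*$ for $|x|\ge3t$, and $u^*=e_3$ for large $|x|$.*
3. *With $U=R_{\theta(t)}Q_{s(t)}(e^{1/t}x)$,*
$$\|u-U-u^*+e_3\|_{L^\infty}+\|\nabla(u-U-u^*)\|+\|\partial_t(u-u^*)\|\le Ct .$$

After reversing time, $u$ is a solution with smooth data that blows up at time $t_0$ and leaves a smooth radiation field.

## 2.3 Sketch of the proof

### 2.3.1 The ansatz

To correct $U$ we must invert $L$, and there are three obstructions. Those due to $Z_1$ and $Z_2$ can be removed by a correction that grows like $|y|$. In the original variables this is a small incoming wave.

The mode $Z_3$ decays too fast for this, so we must impose

$$\langle\partial_t^2U,R_\theta Z_3\rangle=0 .$$

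To leading order this reads $\kappa(s)\Omega^2=\alpha(s)\omega^2$. By Lemma 2, the centrifugal force of the rotation has the sign needed to balance the acceleration of the scale. We can therefore prescribe $s(t)$ and solve for $\Omega$. The rotation needs the direction $e_4$, and this is where $d\ge3$ is used.

At higher orders all three obstructions can be removed by small incoming waves. We construct these waves by solving the wave equation with $r$ as the evolution variable.

### 2.3.2 The perturbation

The error of the approximate solution is $O(\varepsilon^\infty)$. The linearized flow has coefficients of size $\varepsilon^{-2}$. Nevertheless, once the motion of the zero modes is subtracted from the velocity, its energy grows only at the rate $K\omega$.

This costs a power of $\varepsilon$ that depends on $s$. If $s(t)$ approaches $0$ slowly enough, the smallness of the error compensates for the loss.

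## 2.4 Approximate solutions

Fix a smooth monotone step function. A *path* is a smooth function $s:(0,1]\to(0,s_0]$ that starts from $s(1)=s_0$ and is constant except on disjoint intervals of unit length in $\log t$. On those intervals it passes from one value to the next by this step function. Thus

$$|s^{(k)}(t)|\le C_kt^{-k} \tag{2.2}$$

uniformly over all paths.

**Proposition 5.** *There is a nondecreasing function $s_*:(0,1]\to(0,s_0]$, with $s_*(t)\to0$ as $t\to0$, for which the following holds. Call a path admissible if $s\ge s_*$. For every admissible path there are, on a fixed interval $0<t\le t_2$:*

- *a function $\theta$;*
- *a wave map $u^*$, smooth up to $t=0$ and equal to $e_3$ for large $r$;*
- *a smooth symmetric field $\eta^a\perp U$.*

*The map $u^a=(U+\eta^a)/|U+\eta^a|$ equals $u^*$ for $r\ge3t$. Uniformly over admissible paths:*

*(a) $u^a$ solves (1.1) up to an error that is $O(\varepsilon^\infty)$ with all its derivatives;*

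*(b) $|\Omega|\le K\omega$ and $|\dot\Omega|\le K\omega^2$, and each derivative of $U$ and $\eta^a$ is $O(\varepsilon^{-C})$;*

*(c) we have*
$$|\eta^a|\le C\min(1,\varepsilon+r),\qquad |\partial\eta^a|\le C,$$
$$|\partial\eta^a||\partial U|\le K\omega^2,\qquad |\eta^a||\partial U|\le K\varepsilon\omega^2+C\min(1,r).$$

*Proof.* **Step 1: the inner series.** For $u=R_\theta v(t,y)$, equation (1.1) becomes

$$\mathcal R(v):=\varepsilon^2\big(\partial_0^2v+|\partial_0v|^2v\big)-\Delta_yv-|\nabla_yv|^2v=0,\qquad \partial_0=\partial_t+\omega\Lambda+\Omega J .$$

The fields $JQ_s$, $J\Lambda Q_s$ and $J\partial_sQ_s$ point along $e_4$, so they are orthogonal to $Z_3$. Hence the condition $\langle\partial_0^2Q_s,Z_3\rangle=0$ is

$$\kappa\Omega^2=\alpha\omega^2+\dot\omega\langle Z_1,Z_3\rangle+2\omega\dot s\langle\Lambda Z_3,Z_3\rangle+\ddot s\,\|Z_3\|^2+\dot s^2\langle\partial_sZ_3,Z_3\rangle . \tag{2.3}$$

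We impose (2.3). Step 2 will show that it defines a positive $\Omega$.

We look for a formal solution

$$v=\frac{Q_s+\eta}{\sqrt{1+|\eta|^2}},\qquad \eta=\sum_{j\ge1}\varepsilon^{2j}\eta_j,$$

treating $\varepsilon$ as an indeterminate with $\partial_t\varepsilon=\omega\varepsilon$. Each $\eta_j$ will be a finite sum of terms $c(t)\Phi(s(t),y)$. Here $\Phi\in\mathcal A_{2j}$ is symmetric and tangent, and $c$ is a polynomial in $t^{-1}$, in $\Omega$, and in the derivatives of $s$ and $\Omega$.

Suppose that $\eta_1,\dots,\eta_{j-1}$ have been chosen so that $\mathcal R(v)=\varepsilon^{2j}f_j+O(\varepsilon^{2j+2})$. Since $\mathcal R(v)\cdot v=0$, the field $f_j$ is tangent to $Q_s$. By (2.1), it is a finite sum of terms $c\,\Phi$ with $\Phi\in\mathcal A_{2j-2}$ symmetric. After projecting, we may take each $\Phi$ to be tangent.

Adding $\varepsilon^{2j}\eta_j$ to $\eta$ changes $f_j$ by $L\eta_j$. We solve $L\eta_j=-f_j$ term by term with Lemma A of the appendix. For $j=1$ the lemma leaves the remainder $\langle f_1,Z_3\rangle\Xi_3$, which vanishes by (2.3).

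The polynomials $c$ and the functions $\Phi$ obtained in this way do not depend on the path.

**Step 2: the admissible paths.** Step 1 involves only countably many locally bounded functions $K_n(s)$. They are $1/\alpha$, $1/\kappa$, the derivatives of the coefficients in (2.3), and the constants in the expansions of all the $\Phi$. A diagonal argument gives a nondecreasing $s_*$, tending to $0$, such that

$$|K_n(s)|\le C_nt^{-1/4}\qquad\text{whenever } s_*(t)\le s\le s_0 .$$

For admissible paths, (2.2) shows that the right side of (2.3) is $\alpha\omega^2(1+O(t^{1/2}))$. It is therefore positive on a fixed interval $(0,t_1]$. We take $\Omega$ to be the positive root of (2.3), and we set $\theta(t_1)=0$.

Call a function of $t$ *tame* if it and each of its derivatives are $O(t^{-C})$, uniformly over admissible paths. Then $\Omega$, $R_\theta$, all the $c$, and all expansion coefficients are tame. Moreover $|\Omega|\le K\omega$ and $|\dot\Omega|\le K\omega^2$, and the coefficients $c$ occurring in $\eta_1$ are bounded by $K\omega^2$.

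For $r\le2\varepsilon^{1/3}$ and every $\delta>0$, we have

$$|\varepsilon^{2j}\eta_j|\le C\varepsilon^{2j-\delta}\langle y\rangle^{2j-1+\delta}\le C\varepsilon^{2j/3}.$$

Each derivative costs at most a factor $\varepsilon^{-1}$. Asymptotic summation gives a map $u^{\rm in}=(U+\eta^{\rm in})/|U+\eta^{\rm in}|$ that solves (1.1) in this region up to $O(\varepsilon^\infty)$. The term $j=1$ dominates, so

$$|\eta^{\rm in}|\le K\omega^2\varepsilon^2\langle y\rangle^{3/2},\qquad |\partial\eta^{\rm in}|\le K\omega^2\varepsilon\langle y\rangle^{1/2}. \tag{2.4}$$

**Step 3: the outer series.** Near $e_3$ use the coordinate $w=u'$. Equation (1.1) becomes

$$\Box w+F(w,\partial w)=0,\qquad F=\Big(\partial^\alpha w\cdot\partial_\alpha w+\frac{(w\cdot\partial^\alpha w)(w\cdot\partial_\alpha w)}{1-|w|^2}\Big)w . \tag{2.5}$$

Expand each coefficient of the inner series $(R_\theta v)'$ at $y=\infty$. Then substitute $|y|=r/\varepsilon$ and $\log|y|=\log r+1/t$. A term $\varepsilon^{2j}|y|^n$ becomes $\varepsilon^ir^{2j-i}$ with $i=2j-n$. Symmetry gives $i\ge1$, and the weight bound gives $|m|\le3i$. We obtain a formal solution of (2.5):

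$$\hat w=\sum_{i\ge1}\hat w_i,\qquad \hat w_i=\varepsilon^i\sum_{j\ge0}r^{2j-i}p_{ij}(t,\vartheta,\log r). \tag{2.6}$$

Each $p_{ij}$ has tame coefficients. It is a polynomial in $\log r$ and a trigonometric polynomial in $\vartheta$ of degree at most $3i$.

Collecting powers of $\varepsilon$ gives $\Box\hat w_i=-F_i(\hat w_1,\dots,\hat w_{i-1})$. Here $F_i$ is a finite sum of products whose indices add up to $i$.

Work on $\mathcal D=\{0<r<1,\ t+r<t_1\}$, where $t$ may be negative. Write $f\in\mathcal O(a,b)$ if, for all $k$, $\gamma$ and small $\delta>0$,

$$|\partial_t^k\partial_x^\gamma f|\le C\,\varepsilon(t+r)^{a-\delta}\,r^{b-|\gamma|-\delta}.$$

We claim that there are functions $w_i$ on $\mathcal D$ with three properties:

- $w_i$ has angular degree at most $3i$;
- $\Box w_i=-F_i(w_1,\dots,w_{i-1})$;
- for every $n$, $w_i$ differs from the first $n$ terms of $\hat w_i$ by an element of $\mathcal O(i,2n-i)$.

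Argue by induction on $i$. Asymptotic summation in $r$ gives a function $w_i^0$ with the first and third properties. The residual $\Box w_i^0+F_i$ has zero expansion at $r=0$. It therefore lies in $\mathcal O(i,\infty)$, and it has angular degree at most $3i$. Lemma B of the appendix removes it by a correction in $\mathcal O(i,\infty)$. This proves the claim. All these operations preserve symmetry.

In the region $t\ge0$, $r\ge\varepsilon(t)^{1/3}$, we have

$$\varepsilon(t+r)\le Cr^3. \tag{2.7}$$

Indeed, if $r\le t^2$ then $\varepsilon(t+r)\le e\,\varepsilon(t)$. If $r\ge t^2$ then $t+r\le2\sqrt r$.

By (2.7), $w_i=O(\varepsilon(t+r)^{2i/3-\delta})$ in this region. Asymptotic summation in $t+r$ gives, for small $t+r$, a function $w^{\rm out}$ that solves (2.5) up to $O(\varepsilon(t+r)^\infty)$ with all derivatives. Again by (2.7),

$$|w^{\rm out}|\le Cr,\qquad|\partial w^{\rm out}|\le C .$$

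On $\varepsilon^{1/3}\le r\le2\varepsilon^{1/3}$, both $(u^{\rm in})'$ and $w^{\rm out}$ have the double expansion (2.6). Its $(i,j)$ term is $O(\varepsilon^{2(i+j)/3-\delta})$ there. Hence the two functions differ by $O(\varepsilon^\infty)$, with all derivatives.

**Step 4: the exterior and the gluing.** At $t=0$, the functions $w^{\rm out}$ and $\partial_tw^{\rm out}$ vanish to infinite order at $r=0$. Cut them off outside a small fixed disc. Let $u^*$ be the smooth symmetric wave map with these data. On a fixed time interval it satisfies uniform bounds and $|(u^*)'|\le\frac12$.

For small $\tau$, consider the domain of dependence

$$\{0\le t\le\tau,\ \ \tau+t\le r\le5\tau-t\}.$$

On it, all derivatives of $w^{\rm out}$ are bounded. The residual is $O(\varepsilon(5\tau)^\infty)=O(\varepsilon(\tau)^\infty)$. The standard energy estimates and Sobolev's inequality show that $w^{\rm out}-(u^*)'=O(\varepsilon(t)^\infty)$ on $2t\le r\le3t$, with all derivatives.

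Define $u^a$ to be

- $u^{\rm in}$ for $r\le\varepsilon^{1/3}$;
- the map with coordinate $w^{\rm out}$ for $2\varepsilon^{1/3}\le r\le2t$;
- $u^*$ for $r\ge3t$.

In the two gaps, interpolate the coordinate $w$ with radial cut-offs. Put $\eta^a=u^a/(u^a\cdot U)-U$. This proves (a) and (b).

To prove (c), note that

$$|U-e_3|\le K\langle y\rangle^{-1},\qquad |\nabla U|\le K\varepsilon^{-1}\langle y\rangle^{-2},\qquad |U_t|\le K\omega\langle y\rangle^{-1}. \tag{2.8}$$

For $r\le\varepsilon^{1/3}$, (c) follows from (2.4) and (2.8). For $r\ge\varepsilon^{1/3}$, both $U$ and $u^a$ are within $C\min(1,r)$ of $e_3$ and have bounded first derivatives. This gives (c) there. ∎

## 2.5 Perturbation of the approximate solution

### 2.5.1 Rewriting the equations

Write $u=(U+\eta)/|U+\eta|$ with $\eta\perp U$. Let $D$ denote differentiation followed by projection onto $U^\perp$, and put $E_U=D_tU_t$. Then $|E_U|\le K\omega^2$.

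For $v=U+\eta$, equation (1.1) says that $\Box v-2\,\partial^\alpha\!\log|v|\,\partial_\alpha v$ is parallel to $v$. Projecting onto $U^\perp$ along $v$ gives

$$D_t^2\eta+L_U\eta+|U_t|^2\eta-(\eta\cdot U_t)U_t+E_U+\mathcal N(\eta)=0 . \tag{2.9}$$

Here $L_U$ is the Jacobi operator of $U(t)$, and

$$\mathcal N(\eta)=(2D^\alpha\eta\cdot\partial_\alpha U+\eta\cdot E_U)\,\eta-\frac{2\,\eta\cdot D^\alpha\eta}{1+|\eta|^2}\big(\partial_\alpha U+D_\alpha\eta+(\eta\cdot\partial_\alpha U)\eta\big).$$

Let $E$ be the value of the left side of (2.9) at $\eta^a$. It is supported in $r\le3t$ and is $O(\varepsilon^\infty)$ with all derivatives.

Put $\eta=\eta^a+\xi$, and assume for now that

$$|\xi|+|D\xi|\le\varepsilon^3 . \tag{2.10}$$

Taylor's formula and Proposition 5(c) give

$$D_t^2\xi+L_U\xi=f,\qquad |f|\le|E|+K\omega^2|\xi|+a\,|D\xi|, \tag{2.11}$$

where

$$a=K\varepsilon\omega^2+C\min(1,r).$$

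We have used here that the second derivatives of $\mathcal N$ in $(\eta,D\eta)$ are bounded by $K\varepsilon^{-1}$.

### 2.5.2 The corrected energy

**Proposition 6.** *There is a locally bounded function $K_0$, independent of the admissible path, with the following property. Let $\xi$ be smooth, symmetric and compactly supported in $x$. Suppose that it satisfies (2.11) and has zero Cauchy data at $t=\tau$. Then, for $t\ge\tau$,*

$$\|\xi(t)\|+\|D\xi(t)\|\le\frac{K_0}{\varepsilon}\int_\tau^t\exp\Big(\int_{t'}^tK_0\,\omega\Big)\|E(t')\|\,dt' .$$

*Proof.* We pass to the rotating frame, replacing $\xi$ by $R_{-\theta}\xi$. It is then tangent to $P(t,x)=Q_{s(t)}(x/\varepsilon)$. In this proof, a dot on a tangent field denotes $\partial_t$ followed by projection onto $P^\perp$. The symbols $L$ and $q$ refer to $P$.

The operator $D_t$ becomes the dot derivative plus the projection of $\Omega J$. By Proposition 5(b),

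$$\ddot\xi+L\xi=g,\qquad |g|\le|E|+K\omega^2|\xi|+K\omega|\dot\xi|+a|\nabla\xi| . \tag{2.12}$$

Set $z_i=\varepsilon^{-1}Z_i(x/\varepsilon)$ and $\rho=\varepsilon/(\varepsilon^2+r^2)$. The leading terms (1.3) of $z_1$ and $z_2$ do not depend on $t$. Consequently, although $z_1$ and $z_2$ are not in $L^2$, we have for all $i$

$$\|\dot z_i\|\le K\omega,\qquad\|\ddot z_i\|\le K\omega^2,\qquad|\nabla z_i|\le K\varepsilon^{-1}\rho . \tag{2.13}$$

Define

$$c_i=\langle\xi,\varepsilon^{-1}\Xi_i(\cdot/\varepsilon)\rangle,\qquad \zeta=\xi-\sum c_iz_i,\qquad p=\dot\xi-\sum c_i\dot z_i,$$

and

$$H=\|p\|^2+q(\zeta)+\omega^2\|\xi\|^2 .$$

We have $|c_i|\le K\|\xi\|$. By (2.13) and the rescaled form of (1.4),

$$\|\dot\xi\|+|\dot c_i|+\omega|c_i|+\|\nabla\zeta\|+\|\rho\zeta\|\le KH^{1/2}. \tag{2.14}$$

We first estimate $g$. Since $\|\rho\|=\sqrt\pi$ and $\|\min(1,r)\rho\|\le C\varepsilon t^{-1/2}$, we have $\|a\rho\|\le K\varepsilon\omega^2$. Therefore

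$$\|a\nabla\xi\|\le K\|\nabla\zeta\|+K\varepsilon^{-1}\|a\rho\|\sum|c_i|\le K\omega H^{1/2}.$$

It follows that $\|g\|\le\|E\|+K\omega H^{1/2}$.

Next we differentiate $q(\zeta)$. We have $\partial_t\zeta=\dot\zeta-(\zeta\cdot P_t)P$, together with $|P_t|\le K\omega$, $|\nabla P|\le K\rho$ and $|\nabla P_t|\le K\omega\rho$. Hence

$$\Big|\frac d{dt}q(\zeta)-2q(\zeta,\dot\zeta)\Big|\le K\omega\big(\|\nabla\zeta\|^2+\|\rho\zeta\|^2\big).$$

Now $\dot\zeta=p-\sum\dot c_iz_i$, and the $z_i$ lie in the null space of $q$. So $q(\zeta,\dot\zeta)=\langle L\xi,p\rangle$.

On the other hand, (2.12) gives

$$\dot p=-L\xi+g-\sum(\dot c_i\dot z_i+c_i\ddot z_i).$$

The last sum has norm at most $K\omega H^{1/2}$, by (2.13) and (2.14).

The terms $\langle L\xi,p\rangle$ cancel in $\dot H$. Since $\omega$ is decreasing, we obtain

$$\dot H\le K\omega H+2H^{1/2}\|E\| .$$

Finally, $\|\xi\|+\|D\xi\|\le K\varepsilon^{-1}H^{1/2}$. Gronwall's inequality completes the proof. ∎

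### 2.5.3 Choice of the path

Enlarge $K_0$ so that it dominates the finitely many functions $K$ used in Section 2.5 and in (2.8).

The supremum of $\|E(t)\|$ over all admissible paths is $O(\varepsilon^\infty)$. Hence there is a nonincreasing function $M(t)\le t^{-1/4}$, tending to $\infty$ as $t\to0$, such that

$$\varepsilon(t)^{-M(t)}\|E(t)\|=O(\varepsilon^\infty)\quad\text{for all admissible paths.} \tag{2.15}$$

Choose a nondecreasing function $\hat s$ with $s_*\le\hat s\le s_0$ and $\hat s(t)\to0$, such that $K_0\le M(t)$ on $[\hat s(t),s_0]$ for small $t$.

Take a sequence in $(0,s_0]$ whose even terms tend to $\min I$ and whose odd terms tend to $\max I$. Let the path take these values in turn as $t$ decreases. Delay each transition until $\hat s$ is below both values involved.

This path satisfies $s\ge\hat s$, and its set of limit points is $I$. We fix it from now on. For small $t'\le t$,

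$$\exp\Big(\int_{t'}^tK_0\,\omega\Big)\le e^{M(t')/t'}=\varepsilon(t')^{-M(t')} . \tag{2.16}$$

### 2.5.4 Bootstrap

For small $\tau>0$, let $u_\tau$ be the wave map with the same Cauchy data as $u^a$ at $t=\tau$. Let $\xi_\tau$ be the corresponding perturbation. By uniqueness and finite speed of propagation, $\xi_\tau$ is symmetric and is supported in $r\le3t$.

**Proposition 7.** *There is $t_0>0$ such that, for all $\tau<t_0$, the solution $u_\tau$ exists on $[\tau,t_0]$. For every $k$,*

$$\|\xi_\tau(t)\|_{H^k}+\|\partial_t\xi_\tau(t)\|_{H^{k-1}}=O(\varepsilon(t)^\infty),$$

*uniformly in $\tau$.*

*Proof.* Work on the maximal interval on which (2.10) holds. Set

$$N_k=\sum_{|\gamma|\le k}\|D_x^\gamma\xi\|+\sum_{|\gamma|\le k-1}\|D_x^\gamma D_t\xi\| .$$

Proposition 6, (2.15) and (2.16) give $N_1=O(\varepsilon^\infty)$.

Apply $k$ spatial covariant derivatives to the equation for $\xi$, and use the energy identity for $D^\alpha D_\alpha$. The resulting terms are of three kinds.

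- The commutators, the potential, and the terms in which a coefficient is differentiated involve at most $k$ derivatives of $\xi$. Their coefficients are $O(\varepsilon^{-C_k})$.
- The linear term with $k+1$ derivatives has a coefficient bounded by $a\le C$.
- The nonlinear terms of top order have coefficients bounded by $K\varepsilon^{-1}$. By (2.10) and the Gagliardo–Nirenberg inequalities, their norm is at most $C_kN_{k+1}+C_k\varepsilon^{-C_k}N_k$.

Products in the first group are also estimated by (2.10) and Gagliardo–Nirenberg. We obtain

$$N_{k+1}(t)\le C_k\int_\tau^t\Big(N_{k+1}+\varepsilon^{-C_k}\big(N_k+\|E\|_{H^k}\big)\Big)dt' .$$

By induction, $N_k=O(\varepsilon^\infty)$ for every $k$, with constants independent of $\tau$. Covariant and ordinary Sobolev norms differ by at most a power of $\varepsilon$.

Sobolev's inequality now gives $|\xi|+|D\xi|\le C\varepsilon^4$. This strictly improves (2.10) for $t\le t_0$, if $t_0$ is small. A smooth solution of (1.1) can be continued as long as its first derivatives stay bounded. So the maximal interval contains $[\tau,t_0]$. ∎

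## 2.6 Proof of the main theorem

By Proposition 7, the equation and the Arzelà–Ascoli theorem, a sequence $u_\tau$ with $\tau\to0$ converges in $C^\infty_{\rm loc}((0,t_0]\times\mathbb R^2)$. The limit is a wave map

$$u=\frac{U+\eta^a+\xi}{|U+\eta^a+\xi|},$$

where $\xi=O(\varepsilon^\infty)$ in $C^1$ and $\xi$ is supported in $r\le3t$. This proves property 2. Property 1 holds by the choice of the path.

It remains to prove property 3. On $r\ge3t$ we have $u=u^*$. By (2.8), the $L^\infty$ norm of $U-e_3$ and the $L^2$ norm of $\nabla U$ in this region are at most $K\varepsilon/t$.

On $r\le3t$, Proposition 5(c) gives

$$|u-U|+|u^*-e_3|\le Ct,\qquad|\partial(u-U)|+|\partial u^*|\le C .$$

Also $\|U_t\|_{L^2(r\le3t)}\le K\omega\varepsilon t^{-1/2}$. The disc has area $9\pi t^2$, and $K\le t^{-1/4}$ along our path. Property 3 follows. ∎

# 3. Appendix

**Lemma A.** *Let $\Phi\in\mathcal A_{2j-2}$ be symmetric and tangent to $Q_s$. There is a symmetric tangent field $\eta\in\mathcal A_{2j}$ such that*

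$$L\eta=\Phi\quad\text{if }j\ge2,\qquad\qquad L\eta=\Phi-\langle\Phi,Z_3\rangle\,\Xi_3\quad\text{if }j=1 .$$

*Proof.* If $j=1$, then $\Phi=O(|y|^{-1/2})$, so the pairing converges. Subtracting $\langle\Phi,Z_3\rangle\Xi_3$, we may assume in this case that $\langle\Phi,Z_3\rangle=0$.

*Solving at infinity.* For $|y|\ge3$, a tangent field is determined by $\eta'$, and $(L\eta)'=-\Delta\eta'+B\eta'$. On expansions, $B$ lowers the power of $|y|$ by at least $4$ and the weight by at least $2$.

The Laplacian has a right inverse on monomials. It raises the power of $|y|$ by $2$, keeps $m$, and may add a logarithm. We can thus solve $L\eta=\Phi$ formally, in descending powers of $|y|$.

Asymptotic summation gives a symmetric tangent field $\eta^0\in\mathcal A_{2j}$ for which $g=\Phi-L\eta^0$ is a Schwartz function. If $j=1$, then $\eta^0=O(|y|^{3/2})$, and Green's formula gives $\langle g,Z_3\rangle=0$.

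*Removing the obstructions.* Apply the same procedure to the homogeneous equation, starting from the harmonic polynomial $|y|^{2d_i}T_i$. It gives symmetric tangent fields $Y_i$ with $LY_i$ Schwartz. The leading terms have weights $\frac43,\frac43,4$. Hence $Y_1,Y_2\in\mathcal A_2$ and $Y_3\in\mathcal A_4$.

By Green's formula,

$$\langle LY_i,Z_k\rangle=\begin{cases}-2d_i\displaystyle\int_{|y|=1}T_i\cdot T_k&\text{if }d_k=d_i,\\[6pt] 0&\text{if }d_k>d_i .\end{cases}$$

Since $T_1\cdot T_2=0$, this matrix is triangular with nonzero diagonal. By adding a combination of the $Y_i$ to $\eta^0$, we can arrange that $\langle g,Z_k\rangle=0$ for $k=1,2,3$. When $j=1$, only $Y_1$ and $Y_2$ are needed.

*Solving on the sphere.* By conformal invariance, $L\eta^1=g$ is now a self-adjoint elliptic equation on $\widehat{\mathbb C}$. Its right side is smooth and, by Lemma 1, orthogonal to the symmetric kernel. So it has a unique smooth symmetric solution with $\langle\eta^1,\Xi_i\rangle=0$ for all $i$.

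The kernel has constant dimension, so $\eta^1$ depends smoothly on $s$. Thus $\eta^1\in\mathcal A_0$, and $\eta=\eta^0+\eta^1$ is the required field. ∎

**Lemma B.** *Let $a>0$, and let $f\in\mathcal O(a,\infty)$ on $\mathcal D$ be a trigonometric polynomial in $\vartheta$. There is a unique $w\in\mathcal O(a,\infty)$, with the same angular modes, such that $\Box w=f$. Its bounds depend only on the bounds and the angular degree of $f$.*

*Proof.* For the mode $m$, put $v=r^{1/2}w_m$. The equation becomes

$$v_{rr}-v_{tt}=\big(m^2-\tfrac14\big)r^{-2}v-r^{1/2}f_m .$$

With zero data at $r=0$, this is equivalent to

$$v=\mathcal T\Big(\big(m^2-\tfrac14\big)r^{-2}v-r^{1/2}f_m\Big),\qquad \mathcal Tg(t,r)=\frac12\int_0^r\!\int_{t-(r-r')}^{t+(r-r')}g(t',r')\,dt'\,dr' .$$

In the region of integration, $t'+r'\le t+r$. Since $\varepsilon$ is nondecreasing, for $b>0$ and $n>1$ we have

$$|g|\le\varepsilon(t+r)^br^{n-2}\quad\Longrightarrow\quad|\mathcal Tg|\le\frac{\varepsilon(t+r)^br^n}{n(n-1)} .$$

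For $b<a$ and $n(n-1)>2|m^2-\frac14|$, the integral equation is therefore a contraction in the corresponding weighted supremum norm. By uniqueness, its solution does not depend on $b$ or $n$.

Time derivatives of $v$ solve the same equation with differentiated source. The bound for $v_r$ follows by differentiating the integral formula. Higher derivatives in $r$ are then given by the differential equation. ∎
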